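# Global solutions and modified scattering for the quadratic fractional KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\alpha\in(-1,1)\setminus\{0\}$, we prove that small, smooth, localized solutions of $u_t+uu_x-|D|^\alpha u_x=0$ are global and decay at the linear rate $t^{-1/2}$. We also determine their asymptotics, which contain an explicit logarithmic phase. No condition is imposed on the mean of the data. This answers a question of Klein and Saut.

## 1. Introduction

We consider real solutions of
$$u_t+uu_x-|D|^\alpha u_x=0,\qquad u(0)=u_0,\qquad x\in\mathbb R,\quad D=-i\partial_x. \tag{1.1}$$
For $-1<\alpha<0$, some smooth solutions form singularities [CCG]. Klein and Saut [KS, §2.3] asked whether small solutions can be shown to be global, so that weak dispersion prevents the shocks of Burgers' equation.

**Previous results.** To my knowledge, the best results are the following.

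* Ehrnström and Wang [EW1, EW2], extending work on $\alpha=-1$ [HITW], proved that data of size $\varepsilon$ in $H^3$ have lifespan $\gtrsim\varepsilon^{-2}$. In [EW1] they suggest that small localized data might give global solutions when $0<\alpha<1/2$.
* Molinet, Pilod and Vento obtained global smooth solutions from the conservation laws for $\alpha>6/7$ [MPV1], and later for $\alpha>2/3$ [MPV2]. These results give no decay rate.
* For the integrable Benjamin–Ono equation ($\alpha=1$), Ifrim and Tataru [IT1] proved linear decay for exponentially long times.
* Saut and Wang [SW1, SW2] proved global existence and modified scattering when $uu_x$ is replaced by the *cubic* term $u^2u_x$.

**New results.** Fix $\alpha\in(-1,1)\setminus\{0\}$ and put
$$a=1+\alpha,\qquad N=120,\qquad \delta=|\alpha|(1-\alpha)/200.$$
Constants may depend on $\alpha$. We write $u_\lambda$ for the Littlewood–Paley piece of $u$ at frequency $\lambda$.

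**Theorem 1.** *There is $\varepsilon_0>0$ such that, if*
$$\|u_0\|_{H^N}+\|xu_0\|_{H^1}\le\varepsilon\le\varepsilon_0,$$
*then (1.1) has a unique global solution $u\in C(\mathbb R;H^N)$. It satisfies*
$$\|u(t)\|_{H^N}\lesssim\varepsilon\langle t\rangle^{C\varepsilon^2},\qquad \|u(t)\|_{W^{4,\infty}}\lesssim\varepsilon\langle t\rangle^{-1/2}.$$
*More precisely, for all $\lambda>0$,*
$$\|u_\lambda(t)\|_\infty\lesssim\varepsilon\,\lambda^{1-\delta}\langle\lambda\rangle^{-6}(1+|t|\lambda^a)^{-1/2}. \tag{1.2}$$

**Theorem 2.** *For each such solution and each $\xi>0$, there is $W(\xi)\in\mathbb C$ such that, as $t\to\infty$,*
$$u(t,-a\xi^\alpha t)=\frac2{\sqrt t}\operatorname{Re}\Big(W(\xi)\,e^{-i\alpha\xi^at-i\kappa\xi^{1-\alpha}|W(\xi)|^2\log t}\Big)+o(t^{-1/2}),$$
*where*
$$\kappa=\frac1{2^a-2}\quad(\alpha<0),\qquad \kappa=\frac1{2^a-2}-\frac1a\quad(\alpha>0).$$

The decay rate is sharp (see the end of §7). Theorem 1 fails at $\alpha=0$, where (1.1) is Burgers' equation in a moving frame. At $\alpha=-1$ the linear flow does not decay.

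**Method.** We start from the key idea of [EW2], which builds on [HITW, EW1]. One inserts the normal form into the energy and observes that the quartic terms that lose derivatives combine into a commutator. Lemma 3 is an operator version of this idea.

We apply it to the linearized equation, which is solved by the scaling derivative of $u$. This use of the linearized equation, and of the space $\dot H^{-1/2}$, follows [IT1, IKT]. The obstacle is that the linearized normal form is singular at low frequency. We overcome it in §4 by a second normal form in a time-dependent norm, followed by symplectic duality and interpolation. Pointwise bounds then follow from a variant of the Ifrim–Tataru method of testing by wave packets [IT2].

## 2. Preliminaries

Write $\|\cdot\|$ for the $L^2$ norm or operator norm, $\langle f,g\rangle=\int fg$, and
$$\omega(\xi)=\xi|\xi|^\alpha,\qquad L=\partial_t-i\omega(D).$$
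Let $\chi$ be smooth, real and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\psi(\xi)=\chi(\xi)-\chi(2\xi)$ and $f_\lambda=\psi(D/\lambda)f$. Sums over frequencies are dyadic.

### The bootstrap

Equation (1.1) is locally well posed in $H^s$ for $s>3/2$, with persistence of regularity and conservation of the $L^2$ norm (see [LPS]). By approximation and the symmetry $u(-t,-x)$, it suffices to prove the bounds of Theorem 1 for Schwartz data and $t\ge0$.

Let $\varepsilon_1=K\varepsilon$, where $K$ is a large constant chosen in §6. Then take $\varepsilon$ so small that $\varepsilon_1\ll1$ and $\varepsilon_1^2\le\varepsilon$. Assume that on $[0,t_*]$
$$\|u_\lambda(t)\|_\infty\le\varepsilon_1\lambda^{1-\delta}\langle\lambda\rangle^{-6}(1+t\lambda^a)^{-1/2}\quad\text{for all }\lambda>0. \tag{2.1}$$
We will improve $\varepsilon_1$ to $\varepsilon_1/2$. Since $\delta<1-a/2$, (2.1) gives
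$$\mathcal A:=\sum_\lambda\lambda^{-\alpha}\langle\lambda\rangle^2\|u_\lambda\|_\infty\lesssim\varepsilon_1,\qquad
\mathcal B:=\sum_\lambda\langle\lambda\rangle^4\|u_\lambda\|_\infty\lesssim\frac{\varepsilon_1}{\sqrt{1+t}}. \tag{2.2}$$
As $W^{4,\infty}$ is an algebra,
$$\|(u^2)_\lambda\|_\infty\lesssim\langle\lambda\rangle^{-4}\mathcal B^2. \tag{2.3}$$

### Multipliers

A symbol $m(\xi_1,\dots,\xi_n,\eta)$ defines a multilinear operator $M(f_1,\dots,f_n,v)$, where $\eta$ is the frequency of $v$ and $m=1$ gives the product.

Consider a box with sides $l_j$ in some linear coordinates $z$ for $(\xi_1,\dots,\xi_n)$. We say that $m$ has *size* $s$ on this box if $|\partial_z^\beta m|\lesssim_\beta s\,l^{-\beta}$ there, uniformly in $\eta$. No regularity in $\eta$ is required. If $m$ is also supported in the box, then
$$\|M(f_1,\dots,f_n,v)\|\lesssim s\prod_j\|f_j\|_\infty\,\|v\|. \tag{2.4}$$
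Indeed, $m=\int k(y,\eta)e^{-iy\cdot\xi}dy$ with $\int\sup_\eta|k|\,dy\lesssim s$, and $M=\int\prod_j f_j(\cdot-y_j)\,k(y,D)v\,dy$.

The resonance function is $\varphi(\xi,\eta)=\omega(\xi)+\omega(\eta)-\omega(\xi+\eta)$. Where $|\xi+\eta|\gtrsim|\xi|+|\eta|$, it satisfies (compare [EW2])
$$|\varphi|\sim\min(|\xi|,|\eta|)\max(|\xi|^\alpha,|\eta|^\alpha),\qquad|(\xi\partial_\xi)^j(\eta\partial_\eta)^k\varphi|\lesssim|\varphi|. \tag{2.5}$$
To see this, note that $\varphi$ is symmetric and homogeneous. It vanishes only if $\xi\eta(\xi+\eta)=0$, because $s^a$ is strictly subadditive or superadditive. For $|\xi|\ll|\eta|$, use
$$\varphi=\xi\Big(|\xi|^\alpha-\int_0^1\omega'(\eta+s\xi)\,ds\Big).$$

Finally, let $\Pi_fv$ be the bilinear operator with symbol
$$p(\xi,\eta)=1-\chi(16\eta/\xi).$$
It is the product $fv$ without the interactions in which $v$ has much lower frequency than $f$. By (2.4), $\|\Pi_{f_\lambda}\|\lesssim\|f_\lambda\|_\infty$.

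## 3. Modified energies

Call $r(\xi,\eta)$ *admissible* if it is smooth away from the origin, homogeneous of degree one, zero on both axes, and zero in a conic neighbourhood of $\xi+\eta=0$. For such $r$, put $e=r/(i\varphi)$. Let $R_fw$ and $E_fw$ be the operators with symbols $r$ and $e$. By (2.5),
$$|(\xi\partial_\xi)^j(\eta\partial_\eta)^ke|\lesssim\min(|\xi|^{-\alpha},|\eta|^{-\alpha}). \tag{3.1}$$
Hence (2.3) and (2.4) give $\|E_u\|\lesssim\mathcal A$ and $\|E_{uu_x}\|\lesssim\mathcal B^2$.

**Lemma 3.** *Let $S_fw$ denote either $\partial_x\Pi_fw$ or $\partial_x(fw)$. If $Lw+S_uw=F$, then*
$$\frac d{dt}\langle E_uw,w\rangle=\langle R_uw,w\rangle+\langle E_uF,w\rangle+\langle E_uw,F\rangle+O(\mathcal B^2\|w\|^2).$$

*Proof.* We have $L(E_uw)=R_uw-E_{uu_x}w+E_uLw$, and $i\omega(D)$ is skew. So it suffices to prove $\|E_uS_u+S_u^*E_u\|\lesssim\mathcal B^2$. This follows by summation from
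$$\|E_{u_\lambda}S_{u_\mu}+S_{u_\mu}^*E_{u_\lambda}\|\lesssim\Lambda^2\|u_\lambda\|_\infty\|u_\mu\|_\infty,\qquad\Lambda=100\max(1,\lambda,\mu).$$

On input frequencies $|\eta|\le\Lambda$, estimate the two terms separately. In each, the derivative is adjacent to $E_{u_\lambda}$, and all frequencies are $O(\Lambda)$. By (3.1), the symbols of $E_{u_\lambda}\partial_x$ and $\partial_xE_{u_\lambda}$ have size $\Lambda^{1-\alpha}\le\Lambda^2$ there.

On $|\eta|>\Lambda$, the cutoffs $p$ equal $1$. Let $\xi$ and $\zeta$ be the frequencies of $u_\lambda$ and $u_\mu$. The symbol of the sum is the commutator
$$i(\eta+\zeta)e(\xi,\eta+\zeta)-i(\eta+\xi)e(\xi,\eta)
=i\zeta\int_0^1\big(\partial_\eta(\eta e)\big)(\xi,\eta+s\zeta)\,ds-i\xi e(\xi,\eta).$$
By (3.1) it has size $(\lambda+\mu)\langle\lambda\rangle\lesssim\Lambda^2$. Apply (2.4). ∎

**Lemma 4.** *Under (2.1), $\|u(t)\|_{H^N}\lesssim\varepsilon(1+t)^{C\varepsilon_1^2}$.*

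*Proof.* Let $w=\partial_x^Nu$. The usual commutator estimate gives $Lw+\partial_x(uw)=F$ with $\|F\|\lesssim\mathcal B\|w\|$.

After symmetrization, $\frac d{dt}\|w\|^2$ is a cubic form in $u$ whose symbol is a constant times $\sum_j\xi_j^{2N+1}$, on $\xi_1+\xi_2+\xi_3=0$. Use a smooth, even, homogeneous partition of unity and symmetry to restrict it to $|\xi_1|\le2\min(|\xi_2|,|\xi_3|)$. Dividing by $(\xi_2\xi_3)^N$ then shows that $\frac d{dt}\|w\|^2=\langle R_uw,w\rangle$ with $r$ admissible.

Write $w=\partial_x\langle D\rangle^{-1}\tilde w$, with $\|\tilde w\|\le\|u\|_{H^N}$. By (3.1), both $e\,\eta/\langle\eta\rangle$ and $e\,(\xi+\eta)/\langle\xi+\eta\rangle$ have size $\langle\lambda\rangle$ on $|\xi|\sim\lambda$. Therefore
$$|\langle E_uF,w\rangle|+|\langle E_uw,F\rangle|\lesssim\mathcal B^2\|u\|_{H^N}^2.$$
The energy $\mathcal E=\|u\|^2+\|w\|^2-\langle E_uw,w\rangle$ is comparable to $\|u\|_{H^N}^2$. By Lemma 3, $|\mathcal E'|\lesssim\mathcal B^2\mathcal E$. Apply (2.2) and Gronwall's inequality. ∎

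## 4. The linearized equation

Let $U(t,s)$ be the solution operator of
$$Lv+(uv)_x=0. \tag{4.1}$$
It preserves $\partial_xH^\infty$, since $v=h_x$ solves (4.1) whenever $Lh+uh_x=0$. We prove estimates on this dense class. Define
$$\|v\|_{Y_T}^2=\|v\|^2+T^{-1}\|\partial_x^{-1}v\|^2,\qquad I_T=[T-1,2T-1]\cap[0,t_*].$$

**Proposition 5.** *Under (2.1), for $T\ge1$ and $s,t\in I_T$, the operator $U(t,s)$ has norm at most $1+C\varepsilon_1$ on both $Y_T$ and $\dot H^{-1/2}$.*

*Proof.* Throughout, $S_u=\partial_x\Pi_u$.

**Step 1: two normal forms.** Let $B(f,v)$ have symbol
$$b(\xi,\eta)=\frac{(\xi+\eta)(1-p(\xi,\eta))}{\varphi(\xi,\eta)},$$
which is supported in $|\eta|\le|\xi|/8$. Put $\rho=|\eta|^{\min(1,a)}$ and $\alpha_+=\max(\alpha,0)$. By (2.5), on this support
$$|(\xi\partial_\xi)^jb|\lesssim|\xi|^{1-\alpha_+}/\rho\lesssim|\xi|^{1-\alpha}/|\eta|. \tag{4.2}$$
Hence
$$\|B(u,h_x)\|\lesssim\mathcal B\|h\|. \tag{4.3}$$
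By the choice of $b$,
$$(L+S_u)\big(v+B(u,v)\big)=S_uB(u,v)-B(uu_x,v)-B(u,(uv)_x).$$
Write $\sigma=\xi_1+\xi_2$. The first two terms on the right equal $\Pi_uB(u,v_x)$ plus the trilinear expression in $(u,u,v)$ with symbol $\frac i2\sigma G$, where
$$G=G_0-b(\sigma,\eta),\qquad G_0=p(\xi_1,\xi_2+\eta)b(\xi_2,\eta)+p(\xi_2,\xi_1+\eta)b(\xi_1,\eta).$$
Let $Q$ and $Q'$ be the trilinear operators with symbols
$$q=-\frac{\sigma G}{2\varphi(\xi_1,\xi_2)}\qquad\text{and}\qquad i\varphi(\sigma,\eta)\,q.$$
Set $w=v+B(u,v)+Q(u,u,v)$. The trilinear resonance function is $\varphi(\xi_1,\xi_2)+\varphi(\sigma,\eta)$, and its first summand cancels $\frac i2\sigma G$. Thus $(L+S_u)w=F$, where
$$\begin{aligned}F={}&\Pi_uB(u,v_x)-B(u,(uv)_x)+Q'(u,u,v)-Q(u,u,(uv)_x)\\&-2Q(uu_x,u,v)+S_uQ(u,u,v).\end{aligned} \tag{4.4}$$

**Step 2: trilinear bounds.** We claim that, for $\mu\le\lambda$,
$$\|Q(f_\mu,g_\lambda,h_x)\|\lesssim\lambda^{1-2\alpha}\|f_\mu\|_\infty\|g_\lambda\|_\infty\|h\|, \tag{4.5}$$
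$$\|Q'(f_\mu,g_\lambda,h)\|\lesssim\lambda^{1-\alpha}\|f_\mu\|_\infty\|g_\lambda\|_\infty\|h\|. \tag{4.6}$$
Since $q$ is homogeneous of degree $-2\alpha$, we may take $\lambda=1$. Then $|\eta|\lesssim1$ on the support, so $|\eta|\lesssim\rho$. There are three regions.

(a) *$\mu\ll1$.* The cutoffs give exactly $G=b(\xi_2,\eta)-b(\xi_1+\xi_2,\eta)$. On the box with sides $(\mu,1)$, $\rho G$ has size $\mu$ by (4.2), and $1/\varphi$ has size $\mu^{-1}$ by (2.5). So $\rho q$ has size $1$.

(b) *$\mu\sim1$ and $|\sigma|\sim1$.* Here $\rho q$ has size $1$ directly.

(c) *$\mu\sim1$ and $|\sigma|\sim\nu\ll1$.* Use the coordinates $(\sigma,\xi_2)$ and sides $(\nu,1)$. We have
$$\frac{\sigma}{\varphi(\xi_1,\xi_2)}=\frac1{H-|\sigma|^\alpha},\qquad H=\int_0^1\omega'(\xi_2-s\sigma)\,ds\sim1.$$
The symbols $H$ and $\rho G_0$ have size $1$ on boxes with both sides $\sim1$, across $\sigma=0$. The symbol $\rho\,b(\sigma,\eta)$ has size $\nu^{1-\alpha_+}$. If $\alpha<0$, it follows that $\rho q$ has size $\nu^{|\alpha|}$. If $\alpha>0$, then $\rho q$ equals $-\rho G_0/(2H)$, which needs no decomposition in $\nu$, plus a symbol of size $\nu^{\min(\alpha,1-\alpha)}$.

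Summing with (2.4) proves (4.5).

For (4.6), localize to $|\sigma|\sim\nu\lesssim1$ in all three regions. If $|\eta|\notin[\nu/8,8\nu]$, then $\varphi(\sigma,\eta)/\rho$ has size $\nu^{\alpha_+}$ by (2.5). If $|\eta|\in[\nu/8,8\nu]$, treat the terms $\omega(\sigma)$, $\omega(\eta)$ and $\omega(\sigma+\eta)$ separately, the last as a multiplier on the output. After division by $\rho$, each costs $\nu^a/\rho\sim\nu^{\alpha_+}$. For either sign of $\alpha$, the localized operator therefore has norm $O(\nu^{|\alpha|})$. Summation proves (4.6).

**Step 3: the $Y_T$ bound.** By (4.3), (4.5) and (4.6), the first line of (4.4) is $O((1+\mathcal A)\mathcal B^2\|v\|)$ in $L^2$. By (2.3) and (4.5),
$$\|Q(uu_x,u,v)\|\lesssim\mathcal B^2\sum_{\mu,\lambda}\max(\mu,\lambda)^{1-2\alpha}\mu\langle\mu\rangle^{-4}\|u_\lambda\|_\infty\|\partial_x^{-1}v\|\lesssim\mathcal B^3\|\partial_x^{-1}v\|,$$
because $0<2-2\alpha<4$.

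For $\mu\le\lambda$, both $Q(u_\mu,u_\lambda,v)$ and its image under $\Pi_u$ have frequencies $O(\lambda)$. So $S_u$ costs a factor $\lambda\mathcal B$, and the last term of (4.4) obeys the same bound. Also $\|w-v\|\lesssim(1+\mathcal A)\mathcal B\|\partial_x^{-1}v\|$. On $I_T$ we conclude that
$$\|w-v\|\lesssim\varepsilon_1\|v\|_{Y_T},\qquad\|F\|\lesssim\varepsilon_1^2T^{-1}\|v\|_{Y_T}. \tag{4.7}$$

Now $\frac d{dt}\|w\|^2=-\langle(S_u+S_u^*)w,w\rangle+2\langle F,w\rangle$. The symbol of $S_u+S_u^*$ is
$$i(\xi+\eta)p(\xi,\eta)-i\eta\,p(\xi,\xi+\eta).$$
It is smooth away from the origin, homogeneous of degree one, and zero on both axes. By symmetry in the two copies of $w$, we may smoothly restrict it to $|\eta|\le2|\xi+\eta|$. Thus $-\langle(S_u+S_u^*)w,w\rangle=\langle R_uw,w\rangle$ with $r$ admissible. Lemma 3 and (4.7) give
$$\Big|\frac d{dt}\big(\|w\|^2-\langle E_uw,w\rangle\big)\Big|\lesssim\varepsilon_1^2T^{-1}\|v\|_{Y_T}^2.$$
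The quantity being differentiated is $\|v\|^2+O(\varepsilon_1\|v\|_{Y_T}^2)$. Moreover, $L\partial_x^{-1}v=-uv$ gives
$$\Big|\frac d{dt}T^{-1}\|\partial_x^{-1}v\|^2\Big|\lesssim T^{-1}\mathcal B\|v\|\|\partial_x^{-1}v\|\lesssim\varepsilon_1T^{-1}\|v\|_{Y_T}^2.$$
So $\|v\|_{Y_T}^2$ varies on $I_T$ by at most $C\varepsilon_1\sup_{I_T}\|v\|_{Y_T}^2$. This proves the $Y_T$ bound in both time directions.

**Step 4: duality and interpolation.** For two solutions $v,\tilde v$ of (4.1), direct differentiation shows that $\langle v,\partial_x^{-1}\tilde v\rangle$ is constant in time.

The $Y_T$ norm is the $L^2$ norm with Fourier weight $y_0=(1+T^{-1}\eta^{-2})^{1/2}$. Its dual norm under this pairing has weight $y_1=(|\eta|y_0)^{-1}$. The bound for $U(s,t)$ on $Y_T$ therefore gives the bound $1+C\varepsilon_1$ for $U(t,s)$ with weight $y_1$.

By the Stein–Weiss theorem [StW], an operator of norm at most $M$ for two $L^2$ weights has norm at most $M$ for their geometric mean. Here that mean is $|\eta|^{-1/2}$. ∎

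From now on, $v$ denotes the scaling derivative
$$v=atu_t+xu_x+\alpha u.$$
It is the derivative at $\lambda=1$ of the family of solutions $\lambda^\alpha u(\lambda^at,\lambda x)$, whose data are differentiable in every $H^s$. Standard energy estimates for the difference quotients give $v(t)=U(t,0)v_0$, where $v_0=(xu_0)_x+(\alpha-1)u_0$.

**Corollary 6.** *Under (2.1),*
$$\|v_\lambda(t)\|\lesssim\varepsilon(1+t)^{\delta/4}\min(1,\lambda^{1/2}). \tag{4.8}$$

*Proof.* Let $Z_t=Y_{1+t}\cap\dot H^{-1/2}$. The $Y_T$ norm decreases with $T$. Iterating Proposition 5 therefore gives
$$\|U(t,s)\|_{Z_s\to Z_t}\lesssim(1+t)^{C\varepsilon_1}\qquad(0\le s\le t).$$

Since $v_0$ may have nonzero mean, we subtract $v^{\rm lo}=\chi((1+t)D)e^{it\omega(D)}v_0$. As $\|u_0\|_{L^1}+\|xu_0\|\lesssim\varepsilon$, we have $\|\hat v_0\|_{L^2(|\eta|\le\lambda)}\lesssim\varepsilon\lambda^{1/2}$ for $\lambda\lesssim1$. Thus $v^{\rm lo}$ satisfies (4.8), and
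$$\|v^{\rm lo}\|_{H^1}\lesssim\varepsilon(1+t)^{-1/2},\qquad\|(v-v^{\rm lo})(0)\|_{Z_0}\lesssim\varepsilon.$$
The function $v-v^{\rm lo}$ solves (4.1) with source
$$-D\chi'((1+t)D)e^{it\omega(D)}v_0-(uv^{\rm lo})_x.$$
Both terms are $O(\varepsilon/(1+t))$ in $Z_t$. For the second, use $\|f_x\|_{Z_t}\lesssim\|f\|_{H^1}$ and (2.2). Duhamel's formula gives $\|v-v^{\rm lo}\|_{Z_t}\lesssim\varepsilon(1+t)^{C\varepsilon_1}\log(2+t)$, which suffices. ∎

## 5. The solution along a ray

We analyse the ray of frequency $1$. Other rays will be reached by scaling. In this section we assume only that, on an interval of times $t\ge t_0(\alpha)\gg1$, for some $A>0$ and all $\mu>0$,
$$\begin{gathered}\|u_\mu\|_\infty\le A\mu^{1-\delta}(1+t\mu^a)^{-1/2},\qquad t\|u\|_\infty^2\le A,\\
\mu^{-1/2}\|v_\mu\|+t\|(u^2)_\mu\|_\infty\le At^\delta\mu^{-\delta/2}.\end{gathered} \tag{H}$$

The equation and the definition of $v$ give
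$$\partial_x\big(xu+t\omega'(D)u-\tfrac a2tu^2\big)=v+(1-\alpha)u.$$
Hence, for any $q\in C_c^\infty(\mathbb R\setminus\{0\})$,
$$(x+t\omega'(D))\,q(D)u=q(D)g+iq'(D)u,\qquad g=\partial_x^{-1}\big(v+(1-\alpha)u\big)+\tfrac a2tu^2. \tag{5.1}$$
If $q$ has size $1$ and is supported in $|\xi|\sim\mu$, then (H) and Bernstein's inequality imply
$$|(x+t\omega'(D))\,q(D)u|\lesssim At^\delta(\mu^{-\delta}+\mu^{-\delta/2}). \tag{5.2}$$
This is a pointwise bound, so $q$ may depend on the point at which it is used. In particular, we can divide by the symbol $x+t\omega'(\xi)$ away from its zeros.

Put $y=x+at$, $\theta=x+t$ and $\ell=t^{2/5}$. Define
$$m_j(t)=e^{-ij\theta}\chi(\ell(D-j))u\big|_{y=0}\quad(j=0,1,2),\qquad\gamma=t^{1/2}m_1.$$
Then $m_0$ is real and $|\gamma|\lesssim A$.

**Proposition 7.** *Assume (H). There is $c_0>0$ such that*
$$u=2t^{-1/2}\operatorname{Re}(\gamma e^{i\theta})+O\big(At^{-3/5+\delta}\langle y/\ell\rangle^2\big)\qquad(|y|\le c_0t), \tag{5.3}$$
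$$|u_\mu(t,-at)|\lesssim t^{-1/2}|\gamma|+At^{-3/5+\delta}\qquad(1/4\le\mu\le4), \tag{5.4}$$
$$\gamma'=-i\Big(m_0+\frac{|\gamma|^2}{(2^a-2)t}\Big)\gamma+O\big((A+A^3)t^{-21/20}\big). \tag{5.5}$$

*Proof.* **Step 1: local structure.** Let $\beta(\xi)=\chi(16(\xi-1))$, $u^+=\beta(D)u$ and $u^\flat=u-2\operatorname{Re}u^+$.

For $|y|\le c_0t$ with $c_0$ small, we have $|x+t\omega'(\xi)|\gtrsim t\max(1,|\xi|^\alpha)$ on the support of $1-\beta(\xi)-\beta(-\xi)$. Use (5.2) for $\mu\ge t^{-2}$ and the first bound in (H) for $\mu<t^{-2}$. This gives
$$|u^\flat|\lesssim At^{-1+3\delta}\qquad(|y|\le c_0t). \tag{5.6}$$

Next apply (5.2) with $q=\beta(\xi)(\xi-1)/(\omega'(\xi)-a)$, which is smooth because $\omega''(1)\neq0$. We obtain
$$t|(D-1)u^+|\lesssim At^\delta+A|y|t^{-1/2}.$$
Thus $|\partial_y(e^{-i\theta}u^+)|\lesssim At^{-1+\delta}\langle y/\ell\rangle$. Since $m_1$ is an average of $e^{-i\theta}u^+$ at scale $\ell$ about $y=0$,
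$$e^{-i\theta}u^+=t^{-1/2}\gamma+O\big(At^{-3/5+\delta}\langle y/\ell\rangle^2\big). \tag{5.7}$$
This and (5.6) prove (5.3).

For (5.4), the symbol $\psi(\xi/\mu)-\psi(1/\mu)(\beta(\xi)+\beta(-\xi))$ vanishes at $\pm1$. It is therefore smoothly divisible by $\omega'-a$. Apply (5.2) and (5.7) at $y=0$.

**Step 2: the quadratic term.** Call $n(k)$ a *bump* if it is supported in $|k|\le2/\ell$ and has size $1$ there. Write
$$[n]f=e^{-i\theta}n(D-1)f\big|_{y=0},\qquad\chi_\ell(k)=\chi(\ell k).$$
Let $O_*$ denote a bound with constant $C(A+A^2)$.

The kernel of a bump is $O(\ell^{-1}\langle y/\ell\rangle^{-100})$. All quadratic expressions below are globally $O_*(1/t)$ by (H), so the region $|y|>c_0t$ is negligible.

The function $(\operatorname{Re}u^+)^2$ has no frequencies near $1$. Expanding $u^2$ and using (5.6) and (5.7), we get, for every bump $n$,
$$[n]u^2=O_*(t^{-3/2+3\delta}),\qquad[\chi_\ell]u^2=2t^{-1/2}(\gamma m_0+\bar\gamma m_2)+O_*(t^{-8/5+4\delta}). \tag{5.8}$$

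To compute $m_2$, use (5.1) at $y=0$ with $q=\chi_\ell(\xi-2)/(\omega'(\xi)-a)$. The left side is $te^{2i\theta}m_2$. On the right, the term containing $v$ is $O(A\ell^{-1/2}t^\delta)$ by Cauchy–Schwarz. The terms linear in $u$ are $O(A\ell t^{-1/2})$. By (5.3), the remaining term is
$$\tfrac a2q(2)\gamma^2e^{2i\theta}+O_*(t^{-1/10+\delta}).$$
Therefore
$$tm_2=\frac{\gamma^2}{2^a-2}+O_*(t^{-1/10+\delta}). \tag{5.9}$$

**Step 3: the differential equation.** Put $\Omega(k)=\omega(1+k)-1-ak$. Differentiating the definition of $\gamma$ gives
$$t^{-1/2}\gamma'=\Big[\frac1{2t}\chi_\ell+\frac2{5t}k\chi_\ell'+i\Omega\chi_\ell\Big]u-\frac i2\big[(1+k)\chi_\ell\big]u^2.$$
Let $q=\chi_\ell\Omega/\Omega'$. Then $\ell q$ and $q'$ are bumps, and $q'(0)=1/2$. By (5.1),
$$t[i\Omega\chi_\ell]u=i[q]g-[q']u.$$
With $n=\frac12\chi_\ell+\frac25k\chi_\ell'-q'$, it follows that
$$\gamma'=t^{-1/2}[n]u+it^{-1/2}[q]g-\frac i2t^{1/2}\big[(1+k)\chi_\ell\big]u^2.$$
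The bump $n$ vanishes at $0$, so (5.7) gives $[n]u=O(At^{-3/5+\delta})$. Cauchy–Schwarz for the term containing $v$, together with (H) and (5.8), gives
$$[q]g=O_*\big(\ell^{-3/2}t^\delta+\ell^{-1}t^{-1/2+3\delta}\big),\qquad[k\chi_\ell]u^2=O_*(\ell^{-1}t^{-3/2+3\delta}).$$
Hence
$$\gamma'=-i(\gamma m_0+\bar\gamma m_2)+O_*(t^{-11/10+4\delta}).$$
Insert (5.9) and use $\delta\le1/100$ to obtain (5.5). ∎

## 6. Proof of Theorem 1

Let $\tau_0\ge t_0(\alpha)$ be a large constant, and put $t_\lambda=\tau_0\lambda^{-a}\langle\lambda\rangle^{220}$. Fix an absolute constant $C_1$ such that $t_\xi\le C_1t_\lambda$ whenever $1/4\le\xi/\lambda\le4$. Constants below are independent of $K$, and depend on $\tau_0$ only where indicated.

**Early times: $t\le C_1t_\lambda$.** We claim that (2.1) holds with $C(\tau_0)\varepsilon$ in place of $\varepsilon_1$.

If $\lambda\le1$, then $t\lambda^a\lesssim\tau_0$. The linear flow at frequency $\lambda$ is therefore bounded on $L^\infty$ by $C(\tau_0)$. Duhamel's formula and (2.2) give
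$$\|u_\lambda(t)\|_\infty\le C(\tau_0)\lambda\big(\varepsilon+\varepsilon_1^2\log(2+t)\big)\le C(\tau_0)\varepsilon\lambda^{1-\delta}.$$

If $\lambda\ge1$, Lemma 4 and Bernstein's inequality give
$$\|u_\lambda\|_\infty\lesssim\varepsilon\lambda^{1/2-N}(1+t)^{\delta/4}\le C(\tau_0)\varepsilon\lambda^{-118}.$$
Since $(1+t\lambda^a)^{1/2}\le C(\tau_0)\lambda^{110}$, the claim follows.

**Rescaling.** For $\xi>0$, consider the solution
$$u^{(\xi)}(\tau,X)=\xi^{-\alpha}u(\xi^{-a}\tau,X/\xi).$$
For $1\le\tau\le\xi^at_*$, it satisfies the bounds (H) with
$$A=C\varepsilon_1\xi^{1-\alpha}\xi_-^{-\delta},\qquad\xi_-=\min(1,\xi).$$
The first two bounds follow directly from (2.1) and (2.2). For the third, put $\lambda=\mu\xi$ and $t=\xi^{-a}\tau$. Its left side equals
$$\xi^{1-\alpha}\big(\lambda^{-1/2}\|v_\lambda\|+t\|(u^2)_\lambda\|_\infty\big)\lesssim\varepsilon_1\xi^{1-\alpha}(1+t)^{\delta/4}\langle\lambda\rangle^{-1/2},$$
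by (4.8) and (2.3). Now use $1+t\lesssim\tau\xi_-^{-2}$ and $\langle\lambda\rangle^{-1/2}\le(\mu\xi_-)^{-\delta/2}$.

Let $d_\xi=\xi^{1-\alpha-\delta}\langle\xi\rangle^{-6}$. Then $A+A^3\lesssim\varepsilon_1d_\xi\langle\xi\rangle^{11}$, so
$$(A+A^3)\tau^{-1/20}\lesssim\tau_0^{-1/20}\varepsilon_1d_\xi\qquad(\tau\ge\xi^at_\xi). \tag{6.1}$$
Let $\gamma_\xi$ be the amplitude associated with $u^{(\xi)}$. If $t_\xi\le t_*$, the early-time bound gives $|\gamma_\xi|\le C(\tau_0)\varepsilon d_\xi$ at $\tau=\xi^at_\xi$. The bracket in (5.5) is real, so only the error term changes $|\gamma_\xi|$. At all later times, therefore,
$$|\gamma_\xi|\le\big(C(\tau_0)\varepsilon+C\tau_0^{-1/20}\varepsilon_1\big)d_\xi. \tag{6.2}$$

**Late times: $t>C_1t_\lambda$.** Fix $x$. If $x=-a\xi^\alpha t$ for some $\xi\in[\lambda/4,4\lambda]$, apply (5.4), (6.1) and (6.2) to $u^{(\xi)}$.

Otherwise, rescale with $\xi=\lambda$. Then $|X+\tau\omega'|\gtrsim\tau$ on the support of $\psi$. So (5.2) gives $|\psi(D)u^{(\lambda)}|\lesssim A\tau^{-1+\delta}$ at this point, and (6.1) applies.

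Undoing the scaling, we obtain in both cases
$$|u_\lambda(t,x)|\le\big(C(\tau_0)\varepsilon+C\tau_0^{-1/20}\varepsilon_1\big)\lambda^{1-\delta}\langle\lambda\rangle^{-6}(1+t\lambda^a)^{-1/2}.$$

**Conclusion.** Choose $\tau_0$ so that $C\tau_0^{-1/20}\le1/4$. Then choose $K\ge4C(\tau_0)$, and finally choose $\varepsilon_0$ small. This improves (2.1) by a factor of two.

The best constant in (2.1) is $O(\varepsilon)$ at $t=0$ and is continuous in time. Indeed, on compact time intervals the corresponding ratio tends uniformly to zero as $\lambda\to0$, by Duhamel's formula, and as $\lambda\to\infty$, by smoothness. Hence (2.1) holds throughout the lifespan, and Lemma 4 shows that the solution is global.

The bounds of Theorem 1, and also (4.8), pass to general data by approximation. ∎

## 7. Proof of Theorem 2

Fix $\xi$ and rename $u^{(\xi)}$ as $u$. Constants may now depend on the solution and on $\xi$. By (5.5), $|\gamma|^2=\Gamma+O(t^{-1/20})$ for some $\Gamma\ge0$, and
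$$\gamma(t)\exp\Big(i\int_{t_0}^tm_0\,ds+\frac{i\Gamma}{2^a-2}\log t\Big)$$
converges. It suffices to show that
$$\int_{t_0}^tm_0\,ds+\mathbf 1_{\alpha>0}\frac\Gamma a\log t\quad\text{converges}. \tag{7.1}$$
Indeed, $\gamma e^{i\kappa\Gamma\log t}$ then converges. Evaluating (5.3) at $y=0$ and undoing the scaling gives Theorem 2, with $\Gamma=\xi^{1-\alpha}|W(\xi)|^2$.

**The case $\alpha<0$.** On the ray, $|x+t\omega'|\sim t\mu^\alpha$ at frequencies $\mu\lesssim1/\ell$. By (5.2),
$$|m_0|\lesssim t^{-1+\delta}\ell^{-|\alpha|+\delta}.$$
This is integrable, so (7.1) holds.

**The case $\alpha>0$.** Define
$$M(t,x)=\int_{-\infty}^xu(0,x')\,dx'+\int_0^t\big(|D|^\alpha u-\tfrac12u^2\big)\,ds,$$
so that $M_x=u$. Put
$$n_t(\eta)=\frac{\chi(\ell\eta)}{|\eta|^\alpha-a},\qquad z(t)=n_t(D)M\big|_{x=-at}.$$
The symbol $n_t+\chi(\ell\eta)/a$ has size $\mu^\alpha$ on $|\eta|\sim\mu\lesssim1/\ell$. Differentiating along the ray, we find, for some $c>0$,
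$$z'=m_0-\tfrac12n_t(D)u^2+(\partial_tn_t)(D)M=m_0+\frac\Gamma{at}+O(t^{-1-c}).$$
Here we used (5.3) for the quadratic term. The last term is supported at frequencies $\sim1/\ell$ and is $O(\ell t^{-2+3\delta})$ by (5.2). So it remains to prove that $z$ converges.

Let $\ell_1=t^{1-\alpha/4}$. By (5.2), frequencies between $1/\ell_1$ and $2/\ell$ contribute $O(\ell_1t^{-1+3\delta})=o(1)$ to $z$. At lower frequencies, (1.2) allows us to replace $n_t$ by $-1/a$. Thus
$$z=-a^{-1}\chi(\ell_1D)M\big|_{x=-at}+o(1).$$
The initial term of $M$ contributes $o(1)$, because it is bounded, tends to zero at $-\infty$, and $\ell_1=o(t)$. The term $|D|^\alpha u$ contributes $O(t\ell_1^{-a+\delta})=o(1)$. We are left with
$$J(t)=\int_0^t\big(\chi(\ell_1D)u^2\big)(s,-at)\,ds.$$
In this convolution, the region $|x+at|>at/2$ is negligible. Fix a small $r>0$ and split the time integral at $s=rt$.

Suppose $s\le rt$ and $|x|\sim t$. For small $c_1>0$, frequencies $\lambda\ge c_1(t/s)^{1/\alpha}$ contribute $O(s^{-1/2}\,s/t)$ to $u(s,x)$, by (1.2). At lower frequencies, $|x+s\omega'|\sim t$. Identity (5.1), with (1.2) and (4.8), then bounds their contribution by $O(t^{-1+3\delta})$, exactly as in (5.6). So this part of $J$ is $O(r^2)+o(1)$.

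For $rt\le s\le t$, we may replace $u^2$ by $\chi(s^{2/5}D)u^2$, since $\ell_1\gg t^{2/5}$. Apply (5.3) and (5.5) to all rescalings with parameter in a compact set. They show that
$$s\,\chi(s^{2/5}D)u^2(s,x)=I(x/s)+o(1),$$
locally uniformly for $x/s\in(-\infty,0)$. The function $I$ is continuous, being a locally uniform limit of continuous functions. This part of $J$ therefore converges to $\int_r^1I(-a/s)\,ds/s$.

We conclude that $\limsup J-\liminf J\lesssim r^2$. Letting $r\to0$ proves (7.1). ∎

**Sharpness of the decay.** Take $u_0=\varepsilon\phi$, with $\phi$ a fixed real Schwartz function. At each fixed time, $u/\varepsilon$ converges to the linear solution as $\varepsilon\to0$. By (5.5), $|\gamma_\xi|/\varepsilon$ changes by $O_\xi(\tau^{-1/20})$ after time $\tau$, uniformly in $\varepsilon$. Stationary phase for the linear solution then gives
$$\lim_{\varepsilon\to0}\frac{|W(\xi)|}{\varepsilon}=\frac{|\hat\phi(\xi)|}{\sqrt{2\pi|\omega''(\xi)|}},\qquad\hat\phi(\xi)=\int e^{-ix\xi}\phi\,dx.$$
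So $W\not\equiv0$ when $\phi\ne0$ and $\varepsilon$ is small, and the rate $t^{-1/2}$ cannot be improved.
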